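\documentclass[a4paper,12pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\mc}{\mathcal}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\cof}{cof}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\title{\bf Generalized principal eigenvalues and bound states for leaky surfaces and quantum layers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Laplacian in $\R^3$ with an attractive $\delta$-interaction of strength $\alpha$ on an asymptotically planar surface. We prove that, unless the surface is a plane, there is an eigenvalue below the threshold $-\alpha^2/4$ for every $\alpha>0$. This answers a question of P.~Exner. The surface is only assumed to be Lipschitz, its genus is arbitrary, and no rate of flattening is required. A Harnack inequality across the surface provides a positive generalized principal eigenfunction, which we compare with a zero mode of a Dirac operator. We also prove the conjecture that a Dirichlet layer of constant width around a smooth, complete, non-compact, non-planar surface with curvatures vanishing at infinity has a bound state. The usual assumption that the Gauss curvature is integrable is not needed.
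\end{abstract}

\section{Introduction}

\subsection{A model problem}

Take a plane in $\R^3$, deform a bounded part of it, and call the result $\Sigma$. Given $\alpha>0$, consider
\begin{equation}\label{model}
\left\{
\begin{array}{rll}
-\Delta\psi&=\lambda\psi &\text{ in }\R^3\setminus\Sigma,\\
{}[\psi]&=0 &\text{ on }\Sigma,\\
-[\partial_n\psi]&=\alpha\psi &\text{ on }\Sigma,
\end{array}\right.
\end{equation}
where $[\,\cdot\,]$ is the jump in the direction of the normal $n$. This is the eigenvalue problem for $\mc H_\alpha=-\Delta-\alpha\delta_\Sigma$. If $\Sigma=\{x_3=0\}$, the spectrum is $[-\alpha^2/4,+\infty)$, and its bottom corresponds to the positive solution $e^{-\alpha|x_3|/2}$.

Does every deformation create an eigenvalue below $-\alpha^2/4$? Monotonicity with respect to the potential does not answer this, because a deformation removes attraction in some places and adds it in others. We show that the answer is yes, whatever the value of $\alpha$ and the size of the deformation. The deformation may even extend to infinity, provided that its slope tends to zero.

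\subsection{Leaky surfaces}

In quantum mechanics, $\mc H_\alpha$ describes a particle that is attracted to $\Sigma$ but can tunnel away from it, and $\Sigma$ is called a \emph{leaky surface}. The same operator governs the linearized dynamics of a population that diffuses in a field and reproduces on an interface.

For leaky curves in the plane, P.~Exner and T.~Ichinose \cite{EI} proved that bending an asymptotically straight curve produces a bound state for all $\alpha>0$. For asymptotically planar surfaces, the known results concern limiting regimes. P.~Exner and S.~Kondej \cite{EK} obtained bound states for a class of smooth surfaces when $\alpha$ is large. With V.~Lotoreichik \cite{EKL}, they treated graphs of compactly supported functions of small amplitude. Conical surfaces bind for all $\alpha$ \cite{BEL,OP}, but there the effect comes from the curvature at infinity. The existence of bound states for asymptotically planar surfaces and arbitrary $\alpha$ is one of the problems in Exner's review \cite[Section 7]{E}. To our knowledge it has remained open, even for compact deformations of a plane. Theorem \ref{thm:leaky} solves it.

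\subsection{Layers with hard walls}

The same question arises for the Dirichlet Laplacian in the layer of half-width $d$ around a complete non-compact surface whose curvatures vanish at infinity. The threshold is now $(\pi/2d)^2$. This problem was studied by P.~Duclos, P.~Exner and D.~Krej\v{c}i\v{r}\'{\i}k \cite{DEK}, under the assumption that the Gauss curvature $K$ is integrable. Under the same assumption, G.~Carron, P.~Exner and D.~Krej\v{c}i\v{r}\'{\i}k \cite{CEK} proved that a non-planar layer has a bound state in each of the following cases:
\begin{itemize}
\item $\int K\le0$;
\item the layer is thin enough;
\item the mean curvature is not in $L^2$, but its gradient is;
\item there is a cylindrically symmetric end of positive total curvature.
\end{itemize}
C.~Lin and Z.~Lu \cite{LL} treated convex graphs, and Z.~Lu and J.~Rowlett \cite{LR} further classes, including $K\geq0$. The conjecture behind these works, see \cite{LR}, is that no additional condition is needed. Theorem \ref{thm:layer} proves it for smooth surfaces, and also removes the integrability of $K$.

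\subsection{Related works and perspectives}

Our starting point is the approach of H.~Berestycki, R.~Ducasse and L.~Rossi \cite{BDR} to road-field systems, where an equation in an unbounded field is also coupled to a set of lower dimension. They define a generalized principal eigenvalue through positive supersolutions, as in \cite{BNV}. They then prove a Harnack inequality valid up to the road, and use it to obtain a positive eigenfunction as a limit of truncated problems. This eigenfunction exists whether or not there is a bound state, which is what we need. We follow their scheme in Section \ref{sec:harnack}. For \eqref{model}, its outcome is a version of the classical Allegretto--Piepenbrink principle, and we do not claim it as new.

The strict inequalities between eigenvalues in \cite{BDR} rely on a gap condition, which makes the eigenfunction decay exponentially. Here the gap is the very thing to be proved. We assume that there is none, and construct a zero mode of a Dirac operator whose mass changes sign across $\Sigma$. We then show that this zero mode is the positive eigenfunction times a constant spinor. This forces the normal of $\Sigma$ to be constant.

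The use of a spinor is inspired by E.~Witten's proof of the positive mass theorem \cite{Wi}. The zero mode of a flat wall is that of R.~Jackiw and C.~Rebbi \cite{JR}. Identities like the one in Lemma \ref{lem:identity} are known from the study of large mass limits \cite{ALMR,MOP}, and the convergence of sequences of vanishing energy to a positive solution is familiar from criticality theory \cite{PT}. Our pairs of even and odd test functions are modelled on those of \cite{GJ,DEK,CEK}. For layers, we use A.~V.~Pogorelov's area argument \cite{P,Ca}, and we extend a theorem of B.~White \cite{Wh}. White proved that the total curvature belongs to $4\pi\mathbb Z$ when the second fundamental form is in $L^2$. We reach this conclusion from an $H^{-1}$ bound on the mean curvature.

We do not treat general leaky surfaces whose curvatures vanish at infinity but whose normal has no limit. Nor do we treat systems with diffusion along $\Sigma$, which would be the exact analogue of the road-field model.

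\section{Hypotheses and statement of the results}

\subsection{Hypotheses and definitions}

We write $x=(y,x_3)\in\R^2\times\R$. The balls of radius $R$ centred at the origin in $\R^3$ and $\R^2$ are $B_R$ and $D_R$. A norm without subscript is an $L^2$ norm.

A leaky surface is the boundary $\Sigma=\partial E$ of an open set $E\subset\R^3$ such that:
\begin{itemize}
\item[(S1)] near each point of $\Sigma$, up to a rotation, $E$ is the region above a Lipschitz graph;
\item[(S2)] outside some ball, $E$ coincides with $\{x_3>f(y)\}$, where $f:\R^2\to\R$ is globally Lipschitz.
\end{itemize}
We let $n$ be the unit normal pointing into $E$. We call $\Sigma$ \emph{asymptotically planar} if
\begin{equation}\label{ap}
\|\nabla f\|_{L^\infty(\R^2\setminus D_R)}\to0\quad\text{as }R\to+\infty.
\end{equation}
This allows $f$ to be unbounded.

Under (S1)--(S2), the trace inequality $\int_\Sigma u^2\le\eta\|\nabla u\|^2+C_\eta\|u\|^2$ holds for every $\eta>0$. Hence the form
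$$
\mc E_\alpha(u,v):=\int_{\R^3}\nabla u\cdot\nabla v-\alpha\int_\Sigma uv
$$
is closed and bounded below on $H^1(\R^3)$. It defines the self-adjoint operator $\mc H_\alpha$. We abbreviate $\mc E_\alpha(u,u)$ to $\mc E_\alpha(u)$, and likewise for other forms. The generalized principal eigenvalue is
\begin{multline}\label{gpe}
\lambda_1:=\sup\Big\{\lambda\in\R\ :\ \exists\,\psi\in H^1_{loc}(\R^3)\cap C(\R^3),\ \psi>0,\\
\mc E_\alpha(\psi,\varphi)\ge\lambda\int_{\R^3}\psi\varphi\ \text{ for all }0\le\varphi\in C_c^\infty(\R^3)\Big\}.
\end{multline}

For layers the hypotheses are different:
\begin{itemize}
\item[(L)] $\Sigma\subset\R^3$ is a smooth, connected, oriented, complete, non-compact surface. Its shape operator $A=-dn$ tends to $0$ at infinity. The half-width $d>0$ satisfies $d\sup_\Sigma\|A\|_{op}<1$, and the map $(x,t)\mapsto x+tn(x)$ is injective on $\Sigma\times(-d,d)$.
\end{itemize}
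The layer $\Omega$ is the image of this map, and $\lambda_1(\Omega)$ is the bottom of the spectrum of its Dirichlet Laplacian.

\subsection{Statement of the results}

\begin{theorem}\label{thm:leaky}
Assume {\rm(S1)}, {\rm(S2)} and \eqref{ap}, and let $\alpha>0$. The spectrum of $\mc H_\alpha$ below $-\alpha^2/4$ is discrete. If $\Sigma$ is not a plane, then
$$
\lambda_1<-\frac{\alpha^2}{4},
$$
and $\lambda_1$ is an isolated eigenvalue of $\mc H_\alpha$.
\end{theorem}

The analogous statement is false in $\R^N$ for $N\ge4$, see Remark \ref{rem:dim}. We deduce Theorem \ref{thm:leaky} from a rigidity result in which the slope only has to be small.

\begin{theorem}\label{thm:rigid}
There is an absolute constant $\e_0>0$ with the following property. Assume {\rm(S1)} and {\rm(S2)} with $\|\nabla f\|_\infty\le\e_0$. If $\lambda_1\ge-\alpha^2/4$ for some $\alpha>0$, then $E$ is a half-space.
\end{theorem}

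No smallness is imposed on $\Sigma$ inside the ball of (S2), and the radius of that ball is arbitrary. Our result for layers is the following.

\begin{theorem}\label{thm:layer}
Assume {\rm(L)}. If $\Sigma$ is not a plane, then
$$
\lambda_1(\Omega)<\Big(\frac{\pi}{2d}\Big)^2,
$$
and $\lambda_1(\Omega)$ is an isolated eigenvalue of the Dirichlet Laplacian in $\Omega$.
\end{theorem}

The proof of Theorem \ref{thm:rigid} rests on the existence of a generalized principal eigenfunction.

\begin{prop}\label{prop:gpef}
Assume {\rm(S1)} and {\rm(S2)}. Then $\lambda_1$ is the bottom of the spectrum of $\mc H_\alpha$. Problem \eqref{model} with $\lambda=\lambda_1$ has a positive continuous weak solution $\psi\in H^1_{loc}(\R^3)$, and
\begin{equation}\label{picone}
\mc E_\alpha(u)-\lambda_1\|u\|^2\ge\int_{\R^3}\Big|\nabla u-u\frac{\nabla\psi}{\psi}\Big|^2\qquad\text{for all }u\in H^1(\R^3).
\end{equation}
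\end{prop}

We prove this proposition in Section \ref{sec:harnack}. Section \ref{sec:leaky} contains the proofs of Theorems \ref{thm:rigid} and \ref{thm:leaky}, and Section \ref{sec:layer} that of Theorem \ref{thm:layer}. A lemma about the flat interface is proved in the Appendix.

\section{The Harnack inequality and the eigenfunction}\label{sec:harnack}

\begin{lemma}\label{lem:harnack}
Let $0<R<R'$ and $\Lambda>0$. There is $C>0$ such that every non-negative weak solution $\psi\in H^1(B_{R'})$ of \eqref{model} in $B_{R'}$, with $|\lambda|\le\Lambda$, is continuous and satisfies $\sup_{B_R}\psi\le C\inf_{B_R}\psi$.
\end{lemma}

\begin{proof}
Near a point of $\Sigma$, choose coordinates in which $\Sigma$ is the graph of a Lipschitz function $F$. Define the bounded vector field
$$
b:=\alpha\sqrt{1+|\nabla F(y)|^2}\;\mathbf 1_{\{x_3>F(y)\}}\,(0,0,1).
$$
For a test function $\varphi$ supported near this point, integration in $x_3$ gives $\alpha\int_\Sigma\psi\varphi=-\int b\cdot\nabla(\psi\varphi)$. Therefore, in a full neighbourhood of the point,
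$$
\dv(\nabla\psi+b\psi)-b\cdot\nabla\psi+\lambda\psi=0
$$
in the weak sense. Away from $\Sigma$ the same holds with $b=0$. Weak solutions of uniformly elliptic equations in divergence form with bounded coefficients are locally H\"older continuous, and non-negative ones satisfy the local Harnack inequality \cite[Theorems 8.22 and 8.20]{GT}. A finite chain of small balls concludes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:gpef}]
Let $\lambda_*$ be the bottom of the spectrum, and let $\lambda^R$ be the minimum of $\mc E_\alpha(u)/\|u\|^2$ on $H^1_0(B_R)\setminus\{0\}$. By density, $\lambda^R\searrow\lambda_*$. The minimum is attained at some $\psi_R\ge0$, which is positive in $B_R$ by Lemma \ref{lem:harnack}. Normalize it by $\psi_R(0)=1$.

On each fixed ball, Lemma \ref{lem:harnack} bounds $\psi_R$ above and below by positive constants, uniformly for large $R$. Testing the equation with $\zeta^2\psi_R$, where $\zeta$ is a cut-off function, then gives a local $H^1$ bound. A subsequence converges weakly in $H^1_{loc}$ to a positive weak solution $\psi$ with $\lambda=\lambda_*$, and $\psi$ is continuous by the lemma. Thus $\lambda_1\ge\lambda_*$.

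Conversely, let $(\lambda,\tilde\psi)$ be admissible in \eqref{gpe} and let $u\in C_c^\infty(\R^3)$. The function $u^2/\tilde\psi$ is non-negative, compactly supported and in $H^1$, so it can be used as a test function. This gives
$$
\mc E_\alpha(u)-\lambda\|u\|^2\ge\int\Big|\nabla u-u\frac{\nabla\tilde\psi}{\tilde\psi}\Big|^2 .
$$
Hence $\lambda\le\lambda_*$, and so $\lambda_1=\lambda_*$. Taking $\tilde\psi=\psi$ yields \eqref{picone} on $C_c^\infty$. It extends to $H^1$ by density and Fatou's lemma.
\end{proof}

\section{The generalized principal eigenvalue of a leaky surface}\label{sec:leaky}

Dilations preserve (S1), (S2), \eqref{ap} and the Lipschitz constant of $f$. We may therefore take $\alpha=2$, so that the threshold is $-1$. Set
$$
Q(u):=\int_{\R^3}\big(|\nabla u|^2+|u|^2\big)-2\int_\Sigma|u|^2 .
$$
Until the end of the proof of Theorem \ref{thm:rigid}, we assume that $\|\nabla f\|_\infty\le\e\le\frac12$ and that $\lambda_1\ge-1$. By Proposition \ref{prop:gpef}, the latter means that
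\begin{equation}\label{stable}
Q\ge0\quad\text{on }H^1(\R^3).
\end{equation}
In these proofs $C$ denotes \emph{absolute} constants, independent of $E$, $f$ and $\e$. By ``$\e$ small'' we mean smaller than an absolute constant.

\subsection{A Hardy inequality for the bending of the surface}

Fix once and for all a probability density $\rho\in C_c^\infty(D_1)$. On $\R^2$, define
$$
p:=\nabla f,\qquad q:=\rho*p,\qquad \beta:=|p-q|+|\nabla q|,
$$
$$
J:=(1+|p|^2)^{1/2},\qquad a:=(1+|q|^2)^{-1/2}.
$$
The function $\beta$ plays the role of the curvature at unit scale. We have
\begin{equation}\label{small}
|p|,|q|\le\e,\qquad\beta\le C\e,\qquad|\nabla a|+|aJ-1|\le C\e\beta .
\end{equation}
We use the coordinates $(y,t)$, with $t=x_3-f(y)$. This change of variables is bi-Lipschitz and preserves volume. It turns $\nabla_x$ into $(\nabla_y-p\,\partial_t,\partial_t)$. The form associated with the graph of $f$ is thus
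\begin{equation}\label{Qf}
Q_f(u)=\iint\big(|\nabla_yu-p\,\partial_tu|^2+|\partial_tu|^2+u^2\big)\,dy\,dt-2\int J\,u(y,0)^2\,dy .
\end{equation}
By (S2), there is $R_0$ such that $Q=Q_f$ on functions supported in $\{|y|>R_0\}$.

We shall work in the Hilbert space
$$
\mc D:=\{g\in H^1_{loc}(\R^2;\C):\nabla g\in L^2\},\qquad\|g\|_{\mc D}^2:=\|\nabla g\|^2+\|g\|_{L^2(D_1)}^2 .
$$
It embeds compactly in $L^2(D_R)$ for each $R$. It contains the constants, and yet $C_c^\infty(\R^2)$ is dense in it. To see this, truncate the real and imaginary parts of $g$, multiply by logarithmic cut-off functions, whose gradients tend to $0$ in $L^2(\R^2)$, and mollify. This density is where the dimension matters.

\begin{lemma}\label{lem:hardy}
If $\e$ is small, then, with $R_1:=R_0+4$,
\begin{equation}\label{hardy}
\|\beta g\|\le C\|\nabla g\|+C\|g\|_{L^2(D_{R_1})}\qquad\text{for all }g\in\mc D .
\end{equation}
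\end{lemma}

\begin{proof}
First let $g$ be real, smooth and compactly supported in $\{|y|>R_0+2\}$. Put $M:=\|\nabla g\|+\e\|\beta g\|$.

\medskip
\emph{Step 1. An even test function.}\\
Let $u:=g(y)e^{-a(y)|t|}$. Then $\nabla_yu=(\nabla g-|t|g\nabla a)e^{-a|t|}$ is even in $t$, and $\|\nabla_yu\|\le CM$ by \eqref{small}. The derivative $\partial_tu=-a\sgn(t)u$ is odd. The cross term in \eqref{Qf} therefore vanishes, and
\begin{equation}\label{even}
Q(u)=\|\nabla_yu\|^2+\int g^2\Big(\frac{a^2J^2+1}{a}-2J\Big)
=\|\nabla_yu\|^2+\int g^2\,\frac{(aJ-1)^2}{a}\le CM^2 .
\end{equation}

\medskip
\emph{Step 2. An odd test function.}\\
Let $j\in H^1(\R^2)$ be real and supported in $\{|y|\geq R_0+1\}$. Set
$$
c:=a\int_\R|t|e^{-(1+a)|t|}dt=\frac{2a}{(1+a)^2},\qquad v:=\frac{j(y)}{c(y)}\,te^{-|t|}.
$$
Then $Q(v)\le C\|j\|^2_{H^1}$. By \eqref{stable}, the Cauchy--Schwarz inequality holds for $Q$, so \eqref{even} gives $|Q(u,v)|\le CM\|j\|_{H^1}$. On the other hand, by parity,
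\begin{align*}
Q(u,v)&=-\iint\partial_tu\;p\cdot\nabla_yv-\iint\partial_tv\;p\cdot\nabla_yu\\
&=\int g\,p\cdot\nabla j-\int gj\,\frac{p\cdot\nabla c}{c}-\iint\partial_tv\;p\cdot\nabla_yu .
\end{align*}
The last two terms are bounded by $CM\|j\|$, because $|\nabla c|\le C\e\beta$. Hence
$$
\Big|\int g\,p\cdot\nabla j\Big|\le CM\|j\|_{H^1}.
$$
This extends to every $j\in H^1(\R^2)$, on multiplying $j$ by a cut-off function equal to $0$ in $D_{R_0+1}$ and to $1$ outside $D_{R_0+2}$. In other words, the vector field $Y:=gp$ satisfies $\|\dv Y\|_{H^{-1}}\le CM$.

\medskip
\emph{Step 3. Conclusion.}\\
Since $p$ is a gradient, $\curl Y=\nabla g\wedge p$, and so $\|\curl Y\|\le M$. Consequently
$$
\int\frac{|\xi|^2}{1+|\xi|^2}\,|\hat Y(\xi)|^2\,d\xi\le CM^2 .
$$
The operators $Y\mapsto Y-\rho*Y$ and $Y\mapsto\partial_i\rho*Y$ have Fourier multipliers bounded by $C|\xi|(1+|\xi|^2)^{-1/2}$. Thus
$$
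\|Y-\rho*Y\|+\|\nabla(\rho*Y)\|\le CM .
$$
If $k$ is $\rho$ or $\partial_i\rho$, then
$$
\|k*(gp)-g\,(k*p)\|\le\e\int|k(z)|\,\|g(\cdot-z)-g\|\,dz\le C\e\|\nabla g\| .
$$
The last two displays give $\|\beta g\|\le CM=C\|\nabla g\|+C\e\|\beta g\|$. For $\e$ small we obtain $\|\beta g\|\le C\|\nabla g\|$.

For a general $g\in C_c^\infty(\R^2;\C)$, apply this to the real and imaginary parts of $\zeta g$, where $\zeta=0$ in $D_{R_0+3}$, $\zeta=1$ outside $D_{R_0+4}$, $0\le\zeta\le1$ and $|\nabla\zeta|\le2$. Since $\beta\le C$, we get \eqref{hardy}. Density and Fatou's lemma extend it to $\mc D$.
\end{proof}

\subsection{A Dirac operator}

Let $(e_+,e_-)$ be the canonical basis of $\C^2$, and write $\Psi=\Psi_+e_++\Psi_-e_-$. The Pauli matrices
$$
\sigma_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
\sigma_2=\begin{pmatrix}0&-i\\i&0\end{pmatrix},\qquad
\sigma_3=\begin{pmatrix}1&0\\0&-1\end{pmatrix}
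$$
are Hermitian, and $(\sigma\cdot\xi)^2=|\xi|^2$ for $\xi\in\R^3$. We write $\sigma'=(\sigma_1,\sigma_2)$. On $\C^2$-valued functions, define
$$
T:=\sigma\cdot\nabla_x+m,\qquad m:=\mathbf 1_E-\mathbf 1_{\R^3\setminus E}.
$$

\begin{lemma}\label{lem:identity}
For all $\Psi\in H^1(\R^3;\C^2)$,
\begin{equation}\label{identity}
\|T\Psi\|^2=Q(\Psi)+\int_\Sigma|\Psi-(\sigma\cdot n)\Psi|^2 .
\end{equation}
\end{lemma}

\begin{proof}
By density we may take $\Psi\in C_c^\infty$. The Fourier transform gives $\|\sigma\cdot\nabla\Psi\|=\|\nabla\Psi\|$. The real vector field $X$ with components $X_i=\langle\sigma_i\Psi,\Psi\rangle$ satisfies $\dv X=2\,\mathrm{Re}\langle\sigma\cdot\nabla\Psi,\Psi\rangle$. By the divergence theorem on both sides of $\Sigma$,
$$
\|T\Psi\|^2=\|\nabla\Psi\|^2+\|\Psi\|^2+\int m\dv X=\|\nabla\Psi\|^2+\|\Psi\|^2-2\int_\Sigma X\cdot n .
$$
Finally, $|\Psi-(\sigma\cdot n)\Psi|^2=2|\Psi|^2-2X\cdot n$.
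\end{proof}

Put $s:=\sgn t$. In the coordinates $(y,t)$,
\begin{equation}\label{Tcoord}
T=T_0-(\sigma'\cdot p)\,\partial_t+(m-s),\qquad T_0:=\sigma'\cdot\nabla_y+\sigma_3\partial_t+s ,
\end{equation}
and $m-s$ has bounded support by (S2). Let $\chi(t):=e^{-|t|}$, which has norm $1$ in $L^2(\R)$, and let $\bar\partial:=\partial_{y_1}+i\partial_{y_2}$. For a function $g$ of $y$ alone,
\begin{equation}\label{flatmode}
T_0(g\chi e_+)=(\bar\partial g)\,\chi e_- .
\end{equation}
The complementary modes are described by the spaces
\begin{align*}
\mc W&:=\Big\{\Xi\in H^1(\R^3;\C^2):\int_\R\Xi_+(y,t)\chi(t)\,dt=0\text{ for a.e. }y\Big\},\\
\mc Y&:=\Big\{F\in L^2(\R^3;\C^2):\int_\R F_-(y,t)\chi(t)\,dt=0\text{ for a.e. }y\Big\}.
\end{align*}
In particular, there is an orthogonal decomposition
\begin{equation}\label{split}
L^2(\R^3;\C^2)=\{k\chi e_-:k\in L^2(\R^2;\C)\}\oplus\mc Y .
\end{equation}
The next lemma is proved in the Appendix.

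\begin{lemma}\label{lem:flat}
The operator $\bar\partial:\mc D\to L^2(\R^2;\C)$ is onto, and $\|\bar\partial g\|=\|\nabla g\|$. The operator $T_0:\mc W\to\mc Y$ is an isomorphism.
\end{lemma}

\subsection{Existence of a zero mode}

\begin{prop}\label{prop:zero}
If $\e$ is small, there are $\Psi\in H^1_{loc}(\R^3;\C^2)$, $\Psi\not\equiv0$, and a sequence $\Psi_k\in H^1(\R^3;\C^2)$ such that
$$
\Psi_k\to\Psi\ \text{ in }H^1_{loc},\qquad\|T\Psi_k\|\to0 .
$$
\end{prop}

\begin{proof}
\emph{Step 1. An approximate zero mode.}\\
Consider the unit vector $\tilde n:=a\,(-q,1)$, and set
$$
Z(y,t):=e^{-a|t|}\,\frac{1+\sigma\cdot\tilde n}{2}\,e_+ .
$$
We have $(\sigma\cdot\tilde n)Z=Z$ and $\partial_tZ=-asZ$. Therefore $(\sigma_3-\sigma'\cdot q)\partial_tZ+sZ=0$, and \eqref{Tcoord} gives, for $g\in\mc D$,
\begin{equation}\label{TgZ}
T(gZ)=(\sigma'\cdot\nabla g)Z+g\,\sigma'\cdot\nabla_yZ+g\,as\,\sigma'\cdot(p-q)\,Z+(m-s)gZ .
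\end{equation}
The function $Z$ depends on $y$ only through $q$, and it is smooth in $q$. At $q=0$ we have $Z=\chi e_+$ and $\partial Z/\partial q_j=-\frac12\chi\sigma_je_+$. The first and second derivatives of $Z$ in $q$ are bounded by $Ce^{-|t|/2}$ for $|q|\le\frac12$. Moreover $\sum_{i,j}\partial_iq_j\,\sigma_i\sigma_j=\dv q$, because $q$ is a gradient. It follows that
\begin{equation}\label{taylor}
|Z-\chi e_+|\le C\e e^{-|t|/2},\qquad
\Big|\sigma'\cdot\nabla_yZ+\frac12(\dv q)\chi e_+\Big|\le C\e\beta e^{-|t|/2}.
\end{equation}
We collect the leading parts of the two middle terms of \eqref{TgZ} in
$$
G:=-\frac12(\dv q)\,\chi e_++s\chi\,\sigma'\cdot(p-q)\,e_+ .
$$
We have $|G|\le C\beta\chi$, so $gG\in L^2$ for $g\in\mc D$ by Lemma \ref{lem:hardy}. The map $g\mapsto gG$ need not be small. However, the component $G_-$ is odd in $t$, and hence
\begin{equation}\label{triangular}
gG\in\mc Y .
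\end{equation}

\medskip
\emph{Step 2. A triangular operator of index one.}\\
On $\mc X:=\mc D\times\mc W$, define
$$
L_0(g,\Xi):=(\bar\partial g)\chi e_-+\big(gG+T_0\Xi\big),\qquad L_1(g,\Xi):=T(gZ+\Xi).
$$
Choose $R_2\ge R_1$ such that $m-s$ is supported in $B_{R_2}$, in the coordinates $(y,t)$. Set
$$
\mc N(g,\Xi):=\|\nabla g\|+\|\beta g\|+\|\Xi\|_{H^1},\qquad
\mc K(g,\Xi):=\|g\|_{L^2(D_{R_2})}+\|\Xi\|_{L^2(B_{R_2})}.
$$
By Lemma \ref{lem:hardy}, $\mc N+\mc K$ is an equivalent norm on $\mc X$. The seminorm $\mc K$ is compact on $\mc X$. From \eqref{Tcoord}, \eqref{TgZ} and \eqref{taylor} we get
\begin{equation}\label{difference}
\|(L_1-L_0)(g,\Xi)\|\le C\e\,\mc N(g,\Xi)+C\mc K(g,\Xi).
\end{equation}
In particular, both operators are bounded from $\mc X$ to $L^2(\R^3;\C^2)$.

By \eqref{triangular}, $L_0$ is triangular with respect to the decomposition \eqref{split}. Lemma \ref{lem:flat} then shows that $L_0$ is onto. It also shows that the kernel of $L_0$ consists of the pairs $(g,-T_0^{-1}(gG))$ with $g$ constant. Thus $L_0$ is a Fredholm operator of index $1$. The same lemma gives
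$$
\|\nabla g\|\le\|L_0(g,\Xi)\|,\qquad\|\Xi\|_{H^1}\le C\|L_0(g,\Xi)\|+C\|\beta g\| .
$$
Together with \eqref{hardy}, this yields
\begin{equation}\label{apriori}
\mc N(g,\Xi)\le C\|L_0(g,\Xi)\|+C\mc K(g,\Xi).
\end{equation}

\medskip
\emph{Step 3. Conclusion.}\\
Let $L_\tau:=(1-\tau)L_0+\tau L_1$ for $\tau\in[0,1]$. The constants in \eqref{difference} and \eqref{apriori} are absolute. Hence, for $\e$ small,
$$
\mc N(g,\Xi)\le C\|L_\tau(g,\Xi)\|+C\mc K(g,\Xi)\qquad\text{for all }\tau\in[0,1].
$$
Since $\mc K$ is compact, each $L_\tau$ has closed range and finite-dimensional kernel. The index of such an operator, possibly equal to $-\infty$, is locally constant in the operator norm \cite[Theorem IV.5.17]{Kato}. Therefore $L_1$ has index $1$, and its kernel contains some $(g,\Xi)\ne(0,0)$.

Set $\Psi:=gZ+\Xi$. Since $\Xi\in\mc W$ and $Z_+=\frac{1+a}2e^{-a|t|}$, we have $\int_\R\Psi_+\chi\,dt=g$. So $\Psi\equiv0$ would imply $g=0$ and then $\Xi=0$, which is excluded.

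Finally, take $g_k\in C_c^\infty(\R^2)$ with $g_k\to g$ in $\mc D$, and set $\Psi_k:=g_kZ+\Xi\in H^1$. Then $\Psi_k\to\Psi$ in $H^1_{loc}$, and $T\Psi_k=L_1(g_k-g,0)\to0$ in $L^2$.
\end{proof}

\subsection{Comparison with the eigenfunction}

\begin{proof}[Proof of Theorem \ref{thm:rigid}]
Choose $\e_0$ so that Proposition \ref{prop:zero} applies, and return to the variables $x$. Let $\psi$ be the eigenfunction of Proposition \ref{prop:gpef}. Apply \eqref{picone} to the real and imaginary parts of the components of $\Psi_k$. Since $\lambda_1\ge-1$, identity \eqref{identity} gives
$$
\int_{\R^3}\Big|\nabla\Psi_k-\Psi_k\otimes\frac{\nabla\psi}{\psi}\Big|^2+\int_\Sigma|\Psi_k-(\sigma\cdot n)\Psi_k|^2\le\|T\Psi_k\|^2\longrightarrow0 .
$$
Along a subsequence, $\Psi_k$ and $\nabla\Psi_k$ converge a.e.\ in $\R^3$, and the traces converge a.e.\ on $\Sigma$. By Fatou's lemma, both integrals vanish when $\Psi_k$ is replaced by $\Psi$.

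The function $\psi$ is continuous and positive in the whole of $\R^3$, including on $\Sigma$. Hence $\Psi/\psi$ belongs to $W^{1,1}_{loc}(\R^3)$, and the vanishing of the first integral says that its gradient is zero. Thus $\Psi=\psi\,\Phi$ for a constant $\Phi\in\C^2\setminus\{0\}$. The vanishing of the second integral now reads
$$
(\sigma\cdot n(x))\,\Phi=\Phi\qquad\text{for a.e. }x\in\Sigma .
$$
For two such points $x,x'$, we get $|n(x)-n(x')|\,|\Phi|=|\sigma\cdot(n(x)-n(x'))\Phi|=0$. So $n$ is a.e.\ equal to a constant $n_0$.

It follows that $\nabla\mathbf 1_E=n_0\,\delta_\Sigma$ in the sense of distributions. Hence $\mathbf 1_E$ is a.e.\ equal to a non-decreasing, non-constant function of $x\cdot n_0$. In view of (S1), $E$ is a half-space.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:leaky}]
We keep $\alpha=2$, but no longer assume \eqref{stable}. By \eqref{ap}, $f(y)=o(|y|)$ at infinity. Take $\zeta\in C_c^\infty(D_2)$ equal to $1$ on $D_1$. The Lipschitz constant of $(1-\zeta(\cdot/R))f$ tends to $0$ as $R\to+\infty$, and its epigraph differs from that of $f$ by a bounded set. So, for every $\e>0$, hypothesis (S2) holds with a function $f$ such that $\|\nabla f\|_\infty\le\e$. By Theorem \ref{thm:rigid}, $\lambda_1<-1$ unless $\Sigma$ is a plane.

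For such an $f$, the one-dimensional inequality $2Jw(0)^2\le\|w'\|^2+J^2\|w\|^2$ and \eqref{Qf} give $Q_f(u)\ge-\e^2\|u\|^2$. The form $Q-Q_f$ involves only traces on bounded pieces of Lipschitz surfaces, so it is compact on $H^1(\R^3)$. By Weyl's theorem, the essential spectrum of $\mc H_2$ lies in $[-1-\e^2,+\infty)$. As $\e$ is arbitrary, the spectrum below $-1$ is discrete. Since $\lambda_1$ is the bottom of the spectrum, the proof is complete.
\end{proof}

\begin{remark}\label{rem:dim}
In $\R^N$ with $N\ge4$, small compact deformations do not bind. Let $\Sigma$ be the graph of a Lipschitz function $f$ supported in the unit ball of $\R^{N-1}$, with $\|\nabla f\|_\infty\le\e\le1$. With constants depending on $N$, formula \eqref{Qf} gives
$$
Q_f(u)\ge Q_0(u)-C\e\iint_{|y|<1}\big(|\nabla u|^2+u^2\big),\qquad Q_0(u)=\|\nabla_yu\|^2+\|\partial_tu+su\|^2 .
$$
By Hardy's inequality in $\R^{N-1}$, the double integral is at most $CQ_0(u)$. Thus $Q_f\ge0$ for small $\e$.
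\end{remark}

\section{The principal eigenvalue of a layer}\label{sec:layer}

We now assume (L). We write $H=\tr A$ and $K=\det A$. The operators $\nabla$, $\dv$ and $\Delta$ are those of $\Sigma$, and constants may depend on $\Sigma$ and $d$. Let $r$ be the intrinsic distance to a fixed point of $\Sigma$, and let $\ell(R)$ be the length of $\{r=R\}$.

We use one classical fact, due to Fiala, Hartman, and Shiohama and Tanaka \cite{ST}; see also \cite{Ca}. On any smooth, complete, connected, non-compact surface,
$$
\ell'(R)\le2\pi-\int_{\{r<R\}}K\qquad\text{in the sense of distributions on }(0,+\infty).
$$
Let $\Theta\in C^{1,1}([0,+\infty))$ be non-increasing and compactly supported, with $\Theta(0)=1$. Multiply the inequality by $-\Theta'$ and integrate by parts. Since $\ell(0^+)=0$, the coarea formula gives
\begin{equation}\label{fiala}
\int_\Sigma K\,\Theta(r)\le2\pi-\int_\Sigma\Theta''(r).
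\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:layer}]
Put $\mu:=(\pi/2d)^2$. In the coordinates $(x,t)\in\Sigma\times(-d,d)$, the form of the Dirichlet Laplacian minus $\mu$ is
$$
Q_\Omega(u)=\int_\Sigma\int_{-d}^d\Big(|(1-tA)^{-1}\nabla u|^2+|\partial_tu|^2-\mu u^2\Big)\,\mc J\,dt,\qquad\mc J:=1-tH+t^2K .
$$
Since $\mc J\to1$ at infinity, the Poincar\'e inequality in $t$ gives $Q_\Omega(u)\ge-o(1)\|u\|^2$ for $u$ supported in $\{r>R\}$, as $R\to+\infty$. Hence the spectrum below $\mu$ is discrete, as in \cite{DEK,CEK}. We now assume that $Q_\Omega\ge0$, and prove that $\Sigma$ is a plane.

\medskip
\emph{Step 1. Even and odd test functions.}\\
Let $\chi(t):=d^{-1/2}\cos(\pi t/2d)$. We have $\chi'^2-\mu\chi^2=\frac12(\chi^2)''$, so two integrations by parts give $\int(\chi'^2-\mu\chi^2)\mc J\,dt=K$. For every compactly supported Lipschitz function $\varphi$ on $\Sigma$, it follows that
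\begin{equation}\label{L1}
0\le Q_\Omega(\varphi\chi)\le\int_\Sigma\big(K\varphi^2+b\,|\nabla\varphi|^2\big),
\end{equation}
where $b:=\sup_{|t|<d}\mc J\,\|(1-tA)^{-1}\|_{op}^2$ is bounded and tends to $1$ at infinity.

Let $j\in C_c^\infty(\Sigma)$, and suppose that $\varphi=1$ near the support of $j$. Integrating by parts in $t$ and using parity, we find
$$
Q_\Omega(\varphi\chi,jt\chi)=-\int_\Sigma j\int_{-d}^d t\chi\chi'\,\partial_t\mc J\,dt=-\frac12\int_\Sigma jH .
$$
Also, $Q_\Omega(jt\chi)\le C\|j\|^2_{H^1}$. The Cauchy--Schwarz inequality for $Q_\Omega$ gives
\begin{equation}\label{L2}
\Big(\int_\Sigma jH\Big)^2\le C\,Q_\Omega(\varphi\chi)\,\|j\|_{H^1}^2 .
\end{equation}

\medskip
\emph{Step 2. Area growth and total curvature.}\\
Use $\varphi=(1-r/R)_+$ in \eqref{L1}, and its square in \eqref{fiala}. This gives $\int_{\{r<R\}}(2-b)\le2\pi R^2$. Since $b\to1$ at infinity, the area of $\{r<R\}$ is at most $CR^2$ for $R\ge1$.

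Let $\eta$ be smooth and non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,+\infty)$. Set $\varphi_k:=\eta(k^{-1}\log r)$ for integers $k\ge1$. These functions increase to $1$. The area bound gives $\int_{\{e^k<r<e^{2k}\}}r^{-2}\le Ck$, whence
\begin{equation}\label{cutoff}
\|\nabla\varphi_k\|_{L^2}+\|\nabla\varphi_k\|_{L^\infty}\to0 .
\end{equation}
Write $\varphi_k^2=\Theta_k(r)$. Since $(\eta^2)'\le0$, we have $\Theta_k''\ge-Ck^{-2}r^{-2}$ on $(e^k,e^{2k})$, and $\Theta_k''=0$ elsewhere. By \eqref{L1} and \eqref{fiala},
$$
-\frac Ck\le\int_\Sigma K\varphi_k^2\le2\pi+\frac Ck .
$$
Along a subsequence, therefore,
\begin{equation}\label{kappa}
\int_\Sigma K\varphi_k^2\to\kappa\in[0,2\pi].
\end{equation}
Taking $\varphi=\varphi_k$ in \eqref{L1} and \eqref{L2} and passing to the limit, we obtain
\begin{equation}\label{Hminus}
\Big(\int_\Sigma jH\Big)^2\le C\kappa\,\|j\|^2_{H^1}\qquad\text{for all }j\in C_c^\infty(\Sigma).
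\end{equation}

\medskip
\emph{Step 3. A square integrable correction of $A$.}\\
By \eqref{Hminus} and the Riesz theorem, there is $h\in H^1(\Sigma)$ with $h-\Delta h=H$. It is smooth by elliptic regularity. Set
$$
B:=A+\nabla^2h,\qquad\text{so that}\quad\tr B=h .
$$
For a symmetric endomorphism $S$, write $\cof S:=(\tr S)\,\mathrm{Id}-S$. Expanding the squares gives
$$
|B|^2-(\tr B)^2=-2K-2\cof A:\nabla^2h+|\nabla^2h|^2-(\Delta h)^2 .
$$
The Codazzi equations say that $\dv\cof A=0$. The Bochner formula reads
$$
|\nabla^2h|^2-(\Delta h)^2=-\dv\big(\cof(\nabla^2h)\nabla h\big)-K|\nabla h|^2 .
$$
Hence
$$
|B|^2=h^2-2K-K|\nabla h|^2-\dv\big(\cof(A+B)\nabla h\big).
$$
Multiply by $\varphi_k^2$ and integrate. Recall that $A$ is bounded and that $h\in H^1$. By \eqref{cutoff} and \eqref{kappa},
$$
\|\varphi_kB\|^2\le C+2\int_\Sigma\varphi_k\big(|A|+|B|\big)|\nabla h|\,|\nabla\varphi_k|\le C+C\|\varphi_kB\| .
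$$
Letting $k\to+\infty$, we conclude that $B\in L^2(\Sigma)$.

\medskip
\emph{Step 4. The number $\kappa$ is a multiple of $4\pi$.}\\
Since $\nabla h$ is tangent to $\Sigma$, we have $|n-\tau\nabla h|^2=1+\tau^2|\nabla h|^2$. We can thus define smooth maps into the unit sphere by
$$
\nu_\tau:=\frac{n-\tau\nabla h}{|n-\tau\nabla h|},\qquad\tau\in[0,1].
$$
For a tangent vector $X$,
$$
d(n-\tau\nabla h)X=-(1-\tau)AX-\tau BX-\tau\,(AX\cdot\nabla h)\,n .
$$
It follows that $|d\nu_\tau|\le2|A|+|B|$ and $|\partial_\tau\nu_\tau|\le|\nabla h|$. For $\nu:=\nu_1$, it also follows that
$$
|d\nu|\le|B|+|A|\,|\nabla h|\in L^2(\Sigma).
$$

Let $\omega$ be the area form of the sphere. The pull-back $n^*\omega$ is $K$ times the area form of $\Sigma$. By the homotopy formula, $\nu^*\omega-n^*\omega=d\theta$ for a smooth one-form $\theta$ with $|\theta|\le C|\nabla h|(|A|+|B|)$. This bound is the sum of an $L^2$ function and an $L^1$ function. Hence $\int\varphi_k^2\,d\theta=-\int d(\varphi_k^2)\wedge\theta\to0$, by \eqref{cutoff}. Since $\nu^*\omega$ is integrable, we find
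$$
\kappa=\int_\Sigma\nu^*\omega .
$$

By the area formula, $N(z):=\sum_{\nu(x)=z}\sgn\det d\nu(x)$ defines an integrable, integer-valued function on the sphere, and $\int_\Sigma\nu^*(\gamma\omega)=\int\gamma N\omega$ for every smooth $\gamma$. If $\gamma$ has mean zero, then $\gamma\omega=d\vartheta$ for a smooth one-form $\vartheta$ on the sphere, and
$$
\Big|\int_\Sigma\varphi_k\,\nu^*(\gamma\omega)\Big|=\Big|\int_\Sigma d\varphi_k\wedge\nu^*\vartheta\Big|\le\|\vartheta\|_\infty\|\nabla\varphi_k\|\,\|d\nu\|\longrightarrow0 .
$$
Thus $\int\gamma N\omega=0$ for all such $\gamma$. So $N$ is a.e.\ equal to a constant integer, and $\kappa=4\pi N$.

\medskip
\emph{Step 5. Conclusion.}\\
Step 4 and \eqref{kappa} force $\kappa=0$. Then \eqref{Hminus} gives $H\equiv0$, so that $K=-|A|^2/2$. By \eqref{kappa} and monotone convergence, $\int_\Sigma|A|^2=0$. Being complete and connected, $\Sigma$ is a plane.
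\end{proof}

\appendix
\setcounter{section}{1}
\setcounter{equation}{0}
\section*{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:flat}]
\emph{Step 1. The operator $\bar\partial$.}\\
The equality $\|\bar\partial g\|=\|\nabla g\|$ holds on $C_c^\infty(\R^2)$ by the Fourier transform, and on $\mc D$ by density. With the Poincar\'e inequality in $D_1$, it shows that the range of $\bar\partial$ is closed. An $L^2$ function orthogonal to the range is antiholomorphic in the whole plane, hence zero.

\medskip
\emph{Step 2. The operator $T_0$ is bounded below on $\mc W$.}\\
Let $P_\pm:=\pm\partial_t+s$. These operators are formally adjoint to each other, $P_+\chi=0$, and
$$
\|P_\pm w\|^2=\|w'\|^2+\|w\|^2\mp2|w(0)|^2\qquad\text{for }w\in H^1(\R).
$$
The operator $-\partial_t^2-2\delta_0$ has spectrum $\{-1\}\cup[0,+\infty)$, and the eigenspace of $-1$ is spanned by $\chi$. Hence $\|P_+w\|\ge\|w\|$ if $w\perp\chi$, while $\|P_-w\|\ge\|w\|$ for all $w$. In both cases $\|w'\|\le\|P_\pm w\|+\|w\|\le2\|P_\pm w\|$.

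The formal adjoint of $T_0$ is $T_0^*=-\sigma\cdot\nabla+s$. The computation of Lemma \ref{lem:identity}, for the half-spaces $\{\pm t>0\}$, gives, for $\Psi\in H^1(\R^3;\C^2)$,
\begin{align}
\|T_0\Psi\|^2&=\|\nabla_y\Psi\|^2+\|P_+\Psi_+\|^2+\|P_-\Psi_-\|^2,\label{A1}\\
\|T_0^*\Psi\|^2&=\|\nabla_y\Psi\|^2+\|P_-\Psi_+\|^2+\|P_+\Psi_-\|^2.\label{A2}
\end{align}
By \eqref{A1}, $\|\Xi\|_{H^1}\le C\|T_0\Xi\|$ for all $\Xi\in\mc W$. In particular, $T_0\mc W$ is closed.

\medskip
\emph{Step 3. The range is $\mc Y$.}\\
For $\Xi\in\mc W$, we have $(T_0\Xi)_-=\bar\partial\,\Xi_++P_-\Xi_-$. Both terms are orthogonal to $\chi$ for a.e.\ $y$, so $T_0\mc W\subset\mc Y$.

Let $F\in\mc Y$ be orthogonal to $T_0\mc W$. Every element of $H^1(\R^3;\C^2)$ can be written as $g\chi e_++\Xi$, with $g\in H^1(\R^2)$ and $\Xi\in\mc W$. By \eqref{flatmode}, $F$ is then orthogonal to the whole of $T_0H^1$. This means that $\sigma\cdot\nabla F=sF\in L^2$ in the sense of distributions. Therefore $F\in H^1$ and $T_0^*F=0$. By \eqref{A2}, $F$ does not depend on $y$. Since $F\in L^2$, it is zero.
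\end{proof}

\end{document}
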